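\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\bt}{{\mathbf t}}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Rational points on Fano hypersurfaces]{The existence of rational points on smooth Fano hypersurfaces over $\C(s,t)$ is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a complex variety of dimension $r \ge 2$.
By the Tsen--Lang theorem, every form over $K$ of degree $d$ in more than $d^r$ variables has a nontrivial zero.
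We prove that, for an absolute constant $c$ and all large even $d$, no algorithm decides whether a nonsingular form of degree $d$ in $d^r-2^rc$ variables has one.
This remains so when the hypersurface is known to have a zero-cycle of degree $1$ and points everywhere locally.
Hence the existence of rational points on smooth projective rationally connected varieties over a complex function field is decidable if and only if the transcendence degree is at most $1$.
We also prove undecidability for the conic bundles $y^2-az^2=P(x_1,\ldots,x_n)$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

In this paper $k$ is an algebraically closed field of characteristic $0$, and $K$ is a finitely generated extension of $k$ of transcendence degree $r$.
We abbreviate $(t_1,\ldots,t_r)$ to $\bt$.
A \defi{zero} of a form, or of a system of forms, always means a nontrivial zero.

\subsection{Rationally connected varieties}

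Hilbert's tenth problem over a field asks for an algorithm that decides whether a variety has a rational point.
The answer is negative over $\C(s,t)$ by Kim and Roush \cite{KR92}, and over every complex function field of transcendence degree at least $2$ by Eisentr\"ager \cite{Eis04}.
It is now known to be negative over $\Q$ as well \cite{OAI26,BB26}.
All of these proofs use varieties that map onto elliptic curves.

Rationally connected varieties are expected to behave much better.
Over a number field, Colliot-Th\'el\`ene conjectures that the Brauer--Manin obstruction determines whether they have rational points.
The known case of certain Ch\^atelet surfaces \cite{CCS80} is the basis of Poonen's proof that the non-squares form a diophantine set \cite{Poo09a}.
For smooth Fano hypersurfaces of dimension at least $3$, the conjecture predicts the Hasse principle \cite{PV04}, and hence an algorithm.

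Over $K$ there are three positive results.
\begin{itemize}
\item If $r \le 1$, every smooth projective geometrically rationally connected variety has a $K$-point \cite{GHS03}.
\item If $r=2$, de Jong, He and Starr \cite{dJHS11} find $K$-points on certain rationally simply connected varieties whenever an obstruction in the Brauer group vanishes.
\item Over any field of transcendence degree at most $r$ over an algebraically closed field, every form of degree $d$ in more than $d^r$ variables has a zero. This is the \defi{Tsen--Lang theorem} \cite{Lan52}.
\end{itemize}
One may ask whether these are instances of an effective criterion that applies to all rationally connected varieties.
We show that for $r \ge 2$ there is no such criterion, even for smooth hypersurfaces within a bounded distance of the Tsen--Lang range.

\subsection{Main result}

Call a variety over $K$ \defi{everywhere locally soluble} if it has a point over the henselization of $K$ at each nontrivial valuation that is trivial on $k$.

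\begin{theorem}
\label{T:main}
There is an absolute constant $c \in \Z_{>0}$ with the following property.
If $r \ge 2$, then $K$ has a transcendence basis $\bt$ over $k$ such that the statements below hold for every even $d$ and every $n$ with
\[
        c \le n \le d^r-2^rc.
\]
\begin{enumerate}
\item[(a)] No algorithm decides, given a nonsingular form $F$ of degree $d$ in $n$ variables with coefficients in $\Z[\bt]$, whether $F$ has a zero in $K^n$.
\item[(b)] If $n \ge d^{r-1}+r+c$, this remains true when the input is restricted to forms whose hypersurface is everywhere locally soluble and has a zero-cycle of degree $1$.
\end{enumerate}
For a rational function field $K=k(t_1,\ldots,t_r)$, the given variables serve as $\bt$.
\end{theorem}

Thus over $\C(s,t)$ and for large even $d$, the answer is always yes in $d^2+1$ variables, and cannot be computed in $d^2-4c$ variables.
For large $r$ the theorem applies already to smooth quartics.

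\begin{corollary}
The existence of $K$-points on smooth projective geometrically rationally connected varieties is decidable if and only if $r \le 1$.
\end{corollary}

\begin{proof}
For $r \le 1$ a point always exists, by \cite{GHS03}.
For $r \ge 2$, take $d$ large and even, and put $n=d^r-2^rc>d$.
The hypersurfaces in Theorem~\ref{T:main} are then Fano, hence geometrically rationally connected \cite{Cam92,KMM92}.
\end{proof}

\begin{corollary}
Let $K=k(\bt)$, with $r,d,n$ as in Theorem~\ref{T:main}.
Among the nonsingular forms $F$ that have a zero, the least degree of a zero in $k[\bt]^n$ is not bounded by any computable function of $F$.
\end{corollary}

\begin{proof}
Elimination theory decides whether there is a zero of at most a given degree.
\end{proof}

\begin{remark}
The proof shows that the forms in Theorem~\ref{T:main}(b) without a zero cannot all be listed by an algorithm that lists only forms without a zero.
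So no obstruction, cohomological or not, accounts for all of them if its presence can be confirmed by a finite computation.
\end{remark}

\subsection{Conic bundles}

Let $a \in K^\times$, and let $P(x_1,\ldots,x_n)$ be a nonsingular form of even degree.
The equation $y^2-az^2=P(x)w^2$ defines a smooth projective conic bundle over $\PP^{n-1}$, which becomes rational over $K(\sqrt a)$.
We denote it by
\[
        y^2-az^2=P(x).
\]
For $n=2$ these are the surfaces studied in \cite{Poo09a}.

\begin{theorem}
\label{T:conic}
Suppose that $r \ge 2$, and let $\bt$ be the basis constructed for Theorem~\ref{T:main}.
There are integers $n$ and $d$ such that no algorithm decides, given a nonsingular form $P$ of degree $2d$ in $n$ variables over $\Z[\bt]$, whether the conic bundle $y^2-t_2z^2=P(x)$ has a $K$-point.
\end{theorem}

In particular, the problem is undecidable for smooth projective geometrically rational varieties.

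\subsection{Quadrics in two characteristics}

A rationally connected variety has no nonconstant map to an elliptic curve, so we need another way to control its points.
We use reduction modulo a prime.
Solutions will be constructed in characteristic $0$ and excluded in characteristic $5$.
The first ingredient is a projective version of the theorem of Kim and Roush that holds in both characteristics at once.

\begin{theorem}
\label{T:quadrics}
Let $A \subseteq \Z_{>0}$ be recursively enumerable.
There are positive integers $m$ and $\rho$, and an algorithm that attaches to each $a \in \Z_{>0}$ a system $G_a$ of $\rho$ quadratic forms in $m$ variables over $\Z[t_1,t_2]$, with the following properties.
\begin{enumerate}
\item[(a)] For every algebraically closed field $\kappa$ of characteristic $0$ or $5$, the system $G_a$ has a zero over $\kappa(t_1,t_2)$ if and only if $a \in A$.
\item[(b)] The system $G_a$ has zeros over extensions of $\Q(t_1,t_2)$ of degrees $2$ and $3$.
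\end{enumerate}
\end{theorem}

\subsection{Smoothing}

The second ingredient places an arbitrary intersection of quadrics inside a smooth hypersurface that has no further points in characteristic $5$.

\begin{theorem}
\label{T:smoothing}
Let $G=(G_1,\ldots,G_\rho)$ be quadratic forms in $m$ variables over $\Z[\bt]$.
Let $d \ge 4$ be even, and suppose that $2m \le n \le d^r-2^r\rho+m$.
One can compute a nonsingular form $F$ of degree $d$ in $n$ variables over $\Z[\bt]$ with the following properties.
\begin{enumerate}
\item[(a)] Every zero of $G$, extended by $n-m$ coordinates equal to $0$, is a zero of $F$.
\item[(b)] If $\kappa$ is a field of characteristic $5$, every zero of $F$ over $\kappa(\bt)$ arises in this way.
\item[(c)] If $n>d^{r-1}+r+m$, then the hypersurface $F=0$ is everywhere locally soluble over every finite extension of $k(\bt)$.
\end{enumerate}
\end{theorem}

\begin{remark}
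The use of endomorphisms of an elliptic curve as a model of the integers goes back to Denef \cite{Den78}.
The idea of detecting a nonlinear relation between them by a conic, using Tsen's theorem in one direction and a residue in the other, is due to Kim and Roush \cite{KR92}; Section~\ref{S:quadrics} adapts it.
The anisotropic forms in Section~\ref{S:smoothing} are variants of Lang's normic forms \cite{Lan52}.
Controlling a smooth hypersurface through a very singular specialization is also an established method, used for instance in Koll\'ar's examples in \cite{Tre92}.

The closest earlier reduction that we know is Poonen's \cite{Poo09b}.
Over a number field, it passes from arbitrary varieties to smooth projective geometrically integral ones, which need not be rationally connected.
\end{remark}

\subsection{What remains open}

We do not determine the least value of $c$.
In particular, we do not know whether the problem is undecidable for forms in exactly $d^r$ variables.
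The method says nothing about rationally connected varieties over number fields.
Nor does it settle Hilbert's tenth problem for arbitrary varieties over $\C(t)$, for which even the decidability of the first-order theory is open \cite{DF26}.

\subsection{Outline of paper}

Theorems~\ref{T:quadrics} and~\ref{T:smoothing} are proved in Sections~\ref{S:quadrics} and~\ref{S:smoothing}.
Section~\ref{S:valuation} constructs a valuation on $K$ whose residue field is a rational function field of characteristic $5$.
This lets one family of forms serve for every $K$ of a given transcendence degree.
Theorems~\ref{T:main} and~\ref{T:conic} are deduced in Section~\ref{S:undecidable}.

\section{Systems of quadrics in two characteristics}
\label{S:quadrics}

Let $E$ be the elliptic curve $\eta^2=\xi^3-\xi$ over $\Z[1/2]$.
The function $\eta$ defines a morphism $E \to \PP^1$ over $\Z[1/2]$.
Let $\kappa$ be an algebraically closed field of characteristic $0$ or $5$.

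We have $\End E_\kappa=\Z[i]$.
Indeed, the endomorphism ring contains $\Z[i]$, and it has rank at most $2$.
In characteristic $5$ the bound on the rank holds because $\#E(\F_5)=8$, so that $E$ is ordinary.

Put
\[
        B:=\Z[t_1,t_2,\eta_1,\eta_2]/(\eta_1^2-t_1^3+t_1,\ \eta_2^2-t_2^3+t_2).
\]
This is a free $\Z[t_1,t_2]$-module with basis $1,\eta_1,\eta_2,\eta_1\eta_2$.
The ring $L:=B \otimes_{\Z[t_1,t_2]} \kappa(t_1,t_2)$ is the function field of $E_\kappa \times E_\kappa$.
The points $e_j:=(t_j,\eta_j) \in E(L)$ correspond to the two projections.
A rational map between abelian varieties is a homomorphism followed by a translation, so
\[
        E(L)=\Z[i]e_1 \oplus \Z[i]e_2 \oplus E(\kappa).
\]
For $R \in E(L)$, let $[R] \in \Z[i]^2$ be the pair of coefficients of $e_1$ and $e_2$.
Write $R \parallel R'$ if $[R]$ and $[R']$ are linearly dependent over $\Z[i]$.

\begin{lemma}
\label{L:conic}
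Let $R,R' \in E(L)$, and write $\eta(R)=(f:g)$ and $\eta(R')=(f':g')$ in $\PP^1(L)$.
Then $R \parallel R'$ if and only if
\begin{equation}
\label{E:conic}
        fg'\,U^2+f'g\,V^2=gg'\,W^2
\end{equation}
has a solution in $\PP^2(L)$.
\end{lemma}

\begin{proof}
Suppose that $R \parallel R'$.
Then the image of $(R,R') \colon E_\kappa^2 \to E_\kappa^2$ has dimension at most $1$.
After scaling, the coefficients of \eqref{E:conic} lie in the function field of this image.
The Tsen--Lang theorem gives a solution.

Suppose instead that $[R]$ and $[R']$ are independent.
Then $R$ and $R'$ are nonconstant, and \eqref{E:conic} can be written as
\[
        \eta(R)U^2=W^2-\eta(R')V^2.
\]
The group $\operatorname{GL}_2(\Z[i])$ acts on $E_\kappa^2$, and hence on $L$.
Since $\Z[i]$ is a principal ideal domain, we may assume that $[R]=(\gamma,0)$ and $[R']=(\alpha,\beta)$ with $\gamma\beta \ne 0$.

For any nonconstant morphism $\phi \colon E_\kappa \to E_\kappa$, the function $\eta \circ \phi$ has a zero of odd order.
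This is because $\eta$ has a simple zero at $(0,0)$, and each ramification index of $\phi$ equals its inseparable degree, which is $1$ or a power of $5$.

The map $R$ factors through the first projection.
So there is $p \in E(\kappa)$ such that $\eta(R)$ has odd order along $\{p\} \times E_\kappa$.
Let $v$ be the valuation of $L$ attached to this curve.
The restriction of $R'$ to the curve is nonconstant, so $\eta(R')$ is a $v$-unit whose residue is not a square.
It follows that $W^2-\eta(R')V^2$ is nonzero and has even valuation whenever $(V,W) \ne (0,0)$.
On the other hand, $\eta(R)U^2$ is zero or has odd valuation.
Therefore $V=W=0$, and then $U=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:quadrics}]
Every recursively enumerable set is diophantine over $\Z$ \cite{Mat70}, and $\Z$ is diophantine over $\Z[i]$ \cite{Den75}.
In the latter definition, the constant $i$ may be replaced by an unknown with square $-1$, since conjugation fixes $\Z$.
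Introducing unknowns for intermediate results, we obtain a finite system $\Sigma$ in unknowns $\alpha_0,\ldots,\alpha_N$ whose equations have the shapes
\[
        \alpha_j=1, \qquad \alpha_h+\alpha_j=\alpha_l, \qquad \alpha_h\alpha_j=\alpha_l,
\]
such that $a \in A$ if and only if $\Sigma$ has a solution in $\Z[i]$ with $\alpha_0=a$.

Consider the following conditions on points $R_0,\ldots,R_N,S_0,\ldots,S_N \in E(L)$:
\begin{enumerate}
\item[(i)] $e_1 \parallel R_j$, \ $e_2 \parallel S_j$, \ and $e_1+e_2 \parallel R_j+S_j$, for every $j$;
\item[(ii)] $R_0=ae_1$, and $R_j=e_1$ for each equation $\alpha_j=1$ of $\Sigma$;
\item[(iii)] $R_h+R_j=R_l$ for each equation $\alpha_h+\alpha_j=\alpha_l$ of $\Sigma$;
\item[(iv)] $R_h+e_2 \parallel R_l+S_j$ for each equation $\alpha_h\alpha_j=\alpha_l$ of $\Sigma$.
\end{enumerate}
Condition (i) says that $[R_j]=(\alpha_j,0)$ and $[S_j]=(0,\alpha_j)$ for some $\alpha_j \in \Z[i]$.
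Condition (iv) then says that $(\alpha_h,1)$ and $(\alpha_l,\alpha_j)$ are dependent, that is, $\alpha_h\alpha_j=\alpha_l$.
So a solution of (i)--(iv) gives a solution of $\Sigma$ with $\alpha_0=a$.
Conversely, a solution of $\Sigma$ with $\alpha_0=a$ gives the solution $R_j=\alpha_je_1$, $S_j=\alpha_je_2$ of (i)--(iv).
Thus (i)--(iv) can be satisfied if and only if $a \in A$.

We next express (i)--(iv) by multihomogeneous equations over $B$ that do not depend on $\kappa$.
Use a copy of $\PP^2$ for each point and each sum of points that occurs.
Use a copy of $\PP^1$ for each value of $\eta$, and a copy of $\PP^2$ for each instance of \eqref{E:conic}.
Let $Y$ be the product of all these spaces.
The curve $E$, the graph of addition and the graph of $\eta$ are closed subschemes of products of projective spaces over $\Z[1/2]$.
They are therefore cut out by fixed multihomogeneous polynomials with integer coefficients.
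Lemma~\ref{L:conic} takes care of the relation $\parallel$.

Equality with one of the given points $e_1$, $e_2$, $ae_1$ is the vanishing of three $2 \times 2$ minors.
For $e_j$ we use the coordinates $(t_j:\eta_j:1)$.
For $ae_1$ we compute homogeneous coordinates in $B$ that are not all divisible by $5$.
The localization of $B$ at the prime ideal $5B$ is a discrete valuation ring, over which $E$ is an abelian scheme.
So these coordinates also represent $ae_1$ in characteristic $5$.
We obtain equations over $B$, computable from $a$, that have a solution in $Y(L)$ if and only if $a \in A$.
Their number and their multidegrees do not depend on $a$.

Choose an integer $b \ge 1$ bounding all their partial degrees, and embed $Y$ in a projective space by the monomials of multidegree $(b,\ldots,b)$.
The image is cut out by quadratic binomials, the same ones over every field.
Multiply each of our equations by all monomials of complementary multidegree.
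The products are linear forms in the new coordinates, and their common vanishing on $Y$ is equivalent to the original equations.
The squares of these linear forms, together with the binomials, form a system of quadratic forms over $B$.
It has a zero over $L$ if and only if $a \in A$.

Write each variable in the basis $1,\eta_1,\eta_2,\eta_1\eta_2$, and expand each form in the same basis.
This gives a system of quadratic forms over $\Z[t_1,t_2]$ satisfying (a).

Finally, adjoin five new variables and the four forms
\[
        z_0^2-t_1z_1^2, \qquad w_1^2-w_0w_2, \qquad w_1w_2-t_1w_0^2, \qquad w_2^2-t_1w_0w_1.
\]
Over a field, the first has a zero if and only if $t_1$ is a square.
The other three have a common zero if and only if $t_1$ is a cube.
So (a) is preserved, and (b) holds with the extensions generated by $t_1^{1/2}$ and $t_1^{1/3}$.
\end{proof}

\section{Smoothing}
\label{S:smoothing}

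Keep the notation of Theorem~\ref{T:smoothing}.
Let $x_1,\ldots,x_m$ be the variables of $G$.
Put $q:=n-m$, and let $u_1,\ldots,u_q$ be new variables.
The hypothesis on $n$ says that $q \ge m$ and $2^r\rho+q \le d^r$.

\begin{lemma}
\label{L:normic}
There are monomials $\mu_1,\ldots,\mu_\rho,\nu_1,\ldots,\nu_q$ in $\bt$, of degree less than $d$ in each variable, such that
\[
        F_0:=\sum_{l=1}^\rho \mu_l\,G_l(x)^{d/2}+\sum_{j=1}^q \nu_j\,u_j^d
\]
has the following property.
For every field $\kappa$, a point $(x,u) \in \kappa(\bt)^n$ satisfies $F_0(x,u)=0$ if and only if $G(x)=0$ and $u=0$.
\end{lemma}

\begin{proof}
The subgroup $(d/2)\Z^r/d\Z^r$ of $\Z^r/d\Z^r$ has order $2^r$.
Since $2^r\rho+q \le d^r$, we can choose $\rho$ distinct cosets of it, and $q$ distinct elements of $\Z^r/d\Z^r$ outside these cosets.
Let the exponent vectors of the $\mu_l$ represent the cosets, and let those of the $\nu_j$ represent the $q$ elements.

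Give $\kappa(\bt)$ the lexicographic valuation with values in $\Z^r$, which sends each monomial to its exponent vector.
The nonzero summands of $F_0(x,u)$ have valuations that are distinct modulo $d\Z^r$.
So the sum vanishes only if every summand does.
\end{proof}

Let $\Delta$ denote the discriminant of a form of given degree in $n$ variables.
It is a homogeneous polynomial in the coefficients, and in characteristic $0$ it vanishes exactly at the singular forms.

\begin{lemma}
\label{L:pencil}
For $e \ge 3$, put
\[
        H_e:=\sum_{j=1}^m u_jx_j^{e-1}+\sum_{j=1}^q u_j^e.
\]
If $\Phi(x,u)$ is any form of degree $e$ over a field of characteristic $0$, then $\Delta(\Phi+\lambda H_e)$ is a nonzero polynomial in $\lambda$.
\end{lemma}

\begin{proof}
For $j \le m$, the partial derivatives of $H_e$ with respect to $x_j$ and $u_j$ are $(e-1)u_jx_j^{e-2}$ and $x_j^{e-1}+eu_j^{e-1}$.
They vanish together only if $x_j=u_j=0$.
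For $j>m$, the derivative with respect to $u_j$ is $eu_j^{e-1}$.
Hence $H_e$ is nonsingular.
The coefficient of $\lambda^{\deg \Delta}$ in $\Delta(\Phi+\lambda H_e)$ is $\Delta(H_e) \ne 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:smoothing}]
Consider forms
\[
        F=F_0+5\Bigl(\lambda\sum_{j=1}^m u_jx_j^{d-1}+\sum_{j=1}^q h_j(\bt)\,u_j^d\Bigr),
\]
where $\lambda$ is a constant and each $h_j$ is a polynomial of total degree at most $rd$.
Let $f_j:=\nu_j+5h_j$, and let $\tilde f_j$ be its homogenization to a form of degree $rd$ on $\PP^r$.
We impose two conditions:
\begin{enumerate}
\item[(i)] $\Delta(F)$ is a nonzero polynomial in $\bt$;
\item[(ii)] no $r+1$ of the forms $\tilde f_j$ have a common geometric zero in $\PP^r_\Q$.
\end{enumerate}
Each defines a Zariski open subset of the affine space over $\Q$ that parametrizes $(\lambda,h_1,\ldots,h_q)$.
The first is nonempty by Lemma~\ref{L:pencil}, applied with all $h_j$ equal to $\lambda$.
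The second is nonempty because $(\tilde f_j)$ ranges over all $q$-tuples of forms of degree $rd$.
So some integer point satisfies both.
The conditions can be tested with discriminants and resultants, so a search finds such a point.
Let $F$ be the resulting form.

We have $F(x,0)=F_0(x,0)$, which gives (a).
We have $F \equiv F_0 \pmod 5$, so Lemma~\ref{L:normic} gives (b).

For (c), let $v$ be a nontrivial valuation, trivial on $k$, of a finite extension of $k(\bt)$.
Its residue field $\kappa_v$ has transcendence degree at most $r-1$ over $k$.
Let $\tau$ be an element of $\{1,t_1,\ldots,t_r\}$ of least valuation.
The vector $\tau^{-1}(1,t_1,\ldots,t_r)$ reduces to a point of $\PP^r(\kappa_v)$.
By (ii), at most $r$ of the $\tilde f_j$ vanish there.
Hence $\tau^{-rd}f_j$ is a $v$-unit for at least $q-r>d^{r-1}$ indices $j$.

Set $x=0$, and set $u_j=0$ for all the other indices.
Then $\tau^{-rd}F$ becomes a diagonal form with unit coefficients in more than $d^{r-1}$ variables.
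Its reduction has a zero over $\kappa_v$ by the Tsen--Lang theorem.
This zero is nonsingular, because $\kappa_v$ has characteristic $0$.
It therefore lifts to the henselization.
\end{proof}

\section{A valuation with rational residue field}
\label{S:valuation}

Extend the $5$-adic valuation of $\Q$ to a real-valued valuation $w$ of $k$.
This can be done by taking a Gauss extension along a transcendence basis, and then any extension to the algebraic closure.
Let $\tilde k$ be the residue field; it has characteristic $5$.

\begin{lemma}
\label{L:valuation}
There are a transcendence basis $\bt$ of $K/k$ and an extension of $w$ to $K$ such that the $t_j$ are $w$-units and the residue field is the rational function field over $\tilde k$ in their residues.
If $K$ is given as $k(t_1,\ldots,t_r)$, these variables may be taken as $\bt$.
\end{lemma}

\begin{proof}
For a rational function field, use the Gauss valuation.

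In general, write $K=k(s_1,\ldots,s_r,\theta)$, where the $s_j$ are algebraically independent and $f(s,\theta)=0$ for an irreducible polynomial $f$ over $k$.
The hypersurface $f=0$ has a $k$-point at which $\partial f/\partial\theta$ does not vanish.
After translating the coordinates and scaling $f$, we may assume that $f$ has constant term $0$ and that the coefficient of the monomial $\theta$ is $1$.

For a positive integer $N$, substitute $s_j=5^{2N}t_j$ and $\theta=5^Nz$, and put
\[
        g(\bt,z):=5^{-N}f(5^{2N}\bt,5^Nz).
\]
The coefficient of $s^\alpha\theta^l$ is thereby multiplied by $5^{N(2|\alpha|+l-1)}$.
For every monomial of $f$ other than $\theta$, the exponent here is at least $N$.
So for large $N$, all coefficients of $g-z$ have positive valuation.

Let $M$ be the completion of $k(\bt)$ for the Gauss valuation.
Its residue field is $\tilde k(\bt)$.
By Hensel's lemma, $g$ has a root $z \in M$.
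Since $g$ is irreducible over $k(\bt)$, this root defines a $k(\bt)$-embedding of $K$ into $M$.
The induced valuation on $K$ has residue field $\tilde k(\bt)$.
\end{proof}

\section{The existence of rational points is undecidable}
\label{S:undecidable}

Fix a recursively enumerable set $A \subseteq \Z_{>0}$ that is not recursive.
Let $m$, $\rho$ and $G_a$ be given by Theorem~\ref{T:quadrics}, and put $c:=\max(2m,\rho)$.
Suppose that $r \ge 2$, and take $\bt$ and $w$ from Lemma~\ref{L:valuation}.
Theorem~\ref{T:quadrics}(a) gives two implications:
\begin{align}
\label{E:yes}
        a \in A &\implies G_a \text{ has a zero over } K,\\
\label{E:no}
        a \notin A &\implies G_a \text{ has no zero over } \tilde k(\bt).
\end{align}
For the first, take $\kappa=k$.
For the second, take $\kappa$ to be an algebraic closure of $\tilde k(t_3,\ldots,t_r)$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
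The inequalities $c \le n \le d^r-2^rc$ force $d \ge 4$, and they imply the hypothesis on $n$ in Theorem~\ref{T:smoothing}.
Applying that theorem to $G_a$, we compute from $a$ a nonsingular form $F_a$ of degree $d$ in $n$ variables over $\Z[\bt]$.
We claim that $F_a$ has a zero in $K^n$ if and only if $a \in A$.

If $a \in A$, then $F_a$ has a zero by \eqref{E:yes} and Theorem~\ref{T:smoothing}(a).

Conversely, suppose that $F_a$ has a zero in $K^n$.
Divide it by a coordinate of least valuation and reduce modulo the maximal ideal of $w$.
The result is a zero of $F_a$ over $\tilde k(\bt)$.
By Theorem~\ref{T:smoothing}(b), it comes from a zero of $G_a$ over $\tilde k(\bt)$.
So $a \in A$, by \eqref{E:no}.

An algorithm as in (a) would thus decide membership in $A$, which is impossible.

For (b), it suffices to check that every $F_a$ satisfies the stated restrictions.
By Theorems~\ref{T:quadrics}(b) and~\ref{T:smoothing}(a), the hypersurface $F_a=0$ has zero-cycles of degrees $2$ and $3$ over $\Q(\bt)$.
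Their difference gives a zero-cycle of degree $1$ over $K$.
If $n \ge d^{r-1}+r+c$, then $n>d^{r-1}+r+m$, so the hypersurface is everywhere locally soluble by Theorem~\ref{T:smoothing}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:conic}]
Fix an even $d$ and an $n$ with $c \le n \le d^r-2^rc$.
Let $F_0$ be the form attached to $G_a$ by Lemma~\ref{L:normic}.
By Lemma~\ref{L:pencil}, we can find an integer $\lambda$ such that
\[
        P_a:=t_1F_0^2+5\lambda H_{2d}
\]
is nonsingular.
Let $X_a$ be the conic bundle $y^2-t_2z^2=P_a(x,u)$.

If $a \in A$, take a zero $x$ of $G_a$ over $K$.
Then $P_a(x,0)=0$, so setting $y=z=0$ gives a $K$-point of $X_a$.

Conversely, suppose that $X_a(K) \ne \emptyset$.
The residue of $t_2$ is not a square, so $t_2$ is not a square in $K$.
Hence the point is affine in its fibre: there are $(x,u) \in K^n-\{0\}$ and $y,z \in K$ with $y^2-t_2z^2=P_a(x,u)$.
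Scale so that the least valuation of a coordinate of $(x,u)$ is $0$.
Since $w(y^2-t_2z^2)=2\min(w(y),w(z))$, both $y$ and $z$ are $w$-integral.
Reducing gives
\[
        \bar y^2-t_2\bar z^2-t_1F_0(\bar x,\bar u)^2=0 \qquad \text{in } \tilde k(\bt).
\]
The nonzero terms here have lexicographic valuations that are distinct modulo $2\Z^r$.
So all three terms vanish, and $F_0(\bar x,\bar u)=0$.
By Lemma~\ref{L:normic}, $G_a$ has a zero over $\tilde k(\bt)$.
Therefore $a \in A$, by \eqref{E:no}.
\end{proof}

\begin{remark}
The same smoothing gives an arithmetic counterpart: no algorithm decides whether a smooth Fano quartic hypersurface over $\Q(t)$ has a rational point.

To see this, let $V$ be a projective variety over $\Q$.
After a Veronese embedding, it is cut out by quadratic forms $G_l(x_1,\ldots,x_m)$.
For any $q \ge \max(m,4)$, the quartic form
\[
        \sum_l G_l(x)^2+\sum_{j=1}^q u_j^4+tH_4(x,u)
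\]
is nonsingular over $\Q(t)$, by Lemma~\ref{L:pencil}.
A rational point of $V$ gives a zero with $u=0$.
Conversely, a zero over $\Q(t)$ can be scaled to be regular and nonzero at $t=0$.
Its value there makes a sum of rational squares vanish, so it gives a point of $V(\Q)$.
Finally, the existence of rational points on projective varieties over $\Q$ is undecidable, by part (5) of the corollary to Theorem~A of \cite{BB26}.
\end{remark}

\end{document}
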